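# Deep trees contain long ladders: a near-linear form of Hodges' theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hodges proved in 1981 that a class of threshold dimension $k$ has Littlestone dimension less than $2^{k+2}$. Whether the exponential dependence is necessary has remained open. We prove that the Littlestone dimension is $O(k\log^2 k)$, which is optimal up to the logarithmic factors. Consequently, the largest dual Littlestone dimension of a class of Littlestone dimension $\ell$ is $2^{\ell+O(\log \ell)}$. For graphs with no half graph of height $k$, the optimal exponent in the stable regularity lemma is $k^{1+o(1)}$, and the optimal Erdős–Hajnal exponent is $k^{-1+o(1)}$. The proof applies the Sauer–Shelah lemma, in the banned-sequence form of Chase and Freitag, to a real-valued rank of probability distributions.

## 1. Introduction

Logarithms and entropies are in base 2. Let $\mathcal H\subseteq\{0,1\}^{\mathcal X}$.

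The class $\mathcal H$ *shatters a tree of depth $d$* if there are points $x_v$ for $v\in\{0,1\}^{<d}$ and functions $h_\omega\in\mathcal H$ for $\omega\in\{0,1\}^d$ such that $h_\omega(x_v)=\omega_{|v|+1}$ whenever $v$ is a prefix of $\omega$. The *Littlestone dimension* $\operatorname{Ldim}(\mathcal H)$ is the supremum of such $d$. It is also called thicket dimension or Shelah's 2-rank, and it equals the optimal deterministic mistake bound in online learning [L].

The *threshold dimension* $\operatorname{Tdim}(\mathcal H)$ is the supremum of the $k$ for which there are $x_1,\dots,x_k\in\mathcal X$ and $h_1,\dots,h_k\in\mathcal H$ with $h_i(x_j)=1\iff j\le i$.

### Previous results

Shelah [S] proved that the two dimensions are finite together. Hodges [H] gave the bounds
$$\operatorname{Tdim}<2^{\operatorname{Ldim}+1},\qquad \operatorname{Ldim}<2^{\operatorname{Tdim}+2}.$$
Thresholds on a line show that the first bound has the right order. Malliaris and Moran [MM, §7, Problem 2] pose the tightness of Hodges' bounds as an open problem. To my knowledge no subexponential version of the second bound was known. The exponential bound is the one quoted in the recent papers [CT, HL].

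Hatami and Lalov [HL] recently settled a related question. Hodges' theorem bounds the Littlestone dimension of the dual class $\mathcal H^*$ by a double exponential in $\operatorname{Ldim}(\mathcal H)$, and they improve this to $\frac32\cdot 9^{\operatorname{Ldim}(\mathcal H)}$.

### New results

**Theorem 1.** *If $\mathcal H$ shatters a tree of depth $d\ge2$, then*
$$\operatorname{Tdim}(\mathcal H)\ \ge\ \frac{d}{10^6\log^2 d}.$$
*Hence $\operatorname{Tdim}(\mathcal H)\le k$ implies $\operatorname{Ldim}(\mathcal H)=O(k\log^2k)$ for $k\geq 2$.*

The class $\{0,1\}^{k}$ has both dimensions equal to $k$. So the largest Littlestone dimension at threshold dimension $k$ is $k^{1+o(1)}$. I do not know whether the factor $\log^2k$ can be removed.

A graph is *$k$-stable* if it has no distinct vertices $a_1,\dots,a_k,b_1,\dots,b_k$ such that $a_i\sim b_j\iff i\le j$. A vertex set $P$ is *$\varepsilon$-good* if every vertex has at most $\varepsilon|P|$ or at least $(1-\varepsilon)|P|$ neighbours in $P$.

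**Corollary 2.**

1. *If $\operatorname{Ldim}(\mathcal H)=\ell\ge1$, then $\operatorname{Ldim}(\mathcal H^*)=O(\ell^2\,2^\ell)$. The value $2^\ell$ occurs.*
2. *Fix $k\ge2$ and let $\varepsilon$ be sufficiently small. Every sufficiently large $k$-stable graph has an equipartition into at most $\varepsilon^{-O(k\log^2k)}$ sets that are $\varepsilon$-good. Some $k$-stable graphs need $\Omega_k(\varepsilon^{-(k-1)})$ parts.*
3. *Fix $k\ge5$. Every $k$-stable graph on $n$ vertices has a clique or independent set of size at least $\frac12n^{c/(k\log^2k)}$, where $c>0$ is absolute. The exponent cannot exceed $4/k$.*

Part 1 lowers the base 9 of [HL] to the optimal base 2. In parts 2 and 3, the exponents previously obtained through Hodges' theorem were $2^{O(k)}$ and $2^{-O(k)}$; see [MS, MT, CF, CJ].

### Method

Hodges' proof adds one rung to a ladder at the cost of half the depth of the tree. We instead join two long ladders at a small additive cost. This requires the functions of each ladder to be constant on the points of the other. We prepare for it by fixing the values of the functions on a sample of polynomial size. The main difficulty is to bound the rank lost in doing so.

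For this we use an argument resembling one of Chase and Freitag [CF, Lemma 5.11]: ban the patterns on which a rank drops too far, and count the sequences that avoid all bans. We choose a largest set $Q$ on which no pattern is banned. Counting shows that the loss is $O(|Q|\log d)$. If $Q$ is small, the extra rung gained in a join pays for this loss. If $Q$ is large, part of $Q$ itself can be attached to a nearly optimal ladder.

The entropy estimate, the sampling argument and the use of the minimax theorem below are standard techniques. Splitting the domain according to the values of one function goes back to [H]. A distinction between balanced and unbalanced splits also appears in [HL].

## 2. Tools

### Banned sequences

We use the following form of the Sauer–Shelah lemma.

**Lemma 3** ([CF, Corollary 3.9]). *Let $Z$ be a finite set and $j\ge1$. Suppose that for each $j$-element subset $Q\subseteq Z$, some pattern in $\{0,1\}^Q$ is banned. Then at most $\sum_{i<j}\binom{|Z|}{i}$ elements of $\{0,1\}^Z$ have no banned restriction.*

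We also use the elementary bound, valid for real $t\ge0$ and $0<x\le1$,
$$\sum_{i\le t}\binom ni\le x^{-t}(1+x)^n. \tag{1}$$

### Ladders

Fix a shattered tree of depth $d$. Let $V=\{0,1\}^{<d}$ be its set of *nodes* and $\Omega=\{0,1\}^d$ its set of *leaves*. For a leaf $h$ and any node $v$, write $h(v)$ for the value at $x_v$ of the function assigned to $h$. Write $v\prec h$ if $v$ is a prefix of $h$. In that case $h(v)$ is the next bit of $h$.

A *ladder* of length $m\ge0$ consists of nodes $v_1,\dots,v_m$ and leaves $h_0,\dots,h_m$ with $h_i(v_j)=1\iff j\le i$. Its nodes are distinct, and it witnesses $\operatorname{Tdim}\ge m$. Three facts are immediate.

- **(L1)** Deleting $v_j$ and $h_j$ leaves a ladder.
- **(L2)** If a set of leaves realizes every pattern on $P\subseteq V$, then $P$ is the node set of a ladder whose leaves lie in that set.
- **(L3)** Let $A,B$ be ladders. Suppose every leaf of $A$ is 0 on the nodes of $B$, and every leaf of $B$ is 1 on the nodes of $A$. Then $A$ followed by $B$, with the first leaf of $B$ omitted, is a ladder. If moreover some node $u$ has value 0 on all leaves of $A$ and value 1 on all leaves of $B$, then $A,u,B$, with all leaves kept, is a ladder.

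For $f:V\to\mathbb R$, let $f(A)$ be the sum of $f$ over the nodes of $A$. In expressions such as $|A|$ and $A\cap E$, we identify $A$ with its node set. For nonempty $S\subseteq\Omega$ and $\varphi:V\to[0,1]$, put
$$\operatorname{opt}(S,\varphi)=\max\{\varphi(A): A\text{ is a ladder with all leaves in }S\}.$$

### A rank for distributions

For a probability distribution $\sigma$ on $\Omega$, define
$$\mu_\sigma(v)=\Pr_{h\sim\sigma}[v\prec h]\;p_v(1-p_v),\qquad p_v=\Pr_{h\sim\sigma}[h(v)=1\mid v\prec h].$$
Set $\mu_\sigma(v)=0$ if $\Pr[v\prec h]=0$. We regard $\mu_\sigma$ as a measure on $V$ and write $\mu_\sigma(f)=\sum_v f(v)\mu_\sigma(v)$. Its total mass is at most $d/4$, with equality when $\sigma$ is uniform.

**Lemma 4.** *Let $h\sim\sigma$, let $Y$ be a function of $h$, and let $\sigma|Y$ be the conditional distribution of $h$ given $Y$. Let $f:V\to[0,1]$.*

(a) *$\mathbb E\,\mu_{\sigma|Y}(v)\le\mu_\sigma(v)$ for every node $v$.*

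(b) *$\mathbb E\,\mu_{\sigma|Y}(f)\ge\mu_\sigma(f)-\frac12H(Y)$, where $H$ denotes Shannon entropy.*

(c) *If $T\subseteq\Omega$ and $\sigma(T)\ge1-1/d$, then $\mu_{\sigma|T}(f)\ge\mu_\sigma(f)-1$.*

*Proof.* Let $p_{v,w}=\Pr[h(v)=1\mid v\prec h,\ Y=w]$. The law of total variance gives
$$\mu_\sigma(v)-\mathbb E\,\mu_{\sigma|Y}(v)=\sum_w\Pr[v\prec h,\ Y=w]\,(p_{v,w}-p_v)^2 .$$
This proves (a).

By Pinsker's inequality, $(p_{v,w}-p_v)^2$ is at most half the relative entropy of Bernoulli$(p_{v,w})$ with respect to Bernoulli$(p_v)$. Let $B_1,\dots,B_d$ be the bits of the leaf $h$. Summing the display over $v$ therefore gives at most
$$\tfrac12\sum_{i=1}^d I(Y;B_i\mid B_1,\dots,B_{i-1})=\tfrac12 I(Y;h)=\tfrac12H(Y).$$
Since each difference is nonnegative and $f\le 1$, this proves (b).

For (c), apply (b) to the indicator of $T$. Its entropy is at most 1, and the complement of $T$ contributes at most $\frac1d\cdot\frac d4$ to the expectation. Hence $\mu_{\sigma|T}(f)\ge\mu_\sigma(f)-\frac12-\frac14$. ∎

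## 3. Proof of Theorem 1

The root gives a ladder of length 1, which suffices for $d<16$. A ladder of length $d$ also suffices. So assume that $d\ge16$ and that **every ladder has at most $d-1$ nodes and at most $d$ leaves**. Put
$$L=\log d\ge4,\qquad K=10^5L^2,\qquad b(t)=\frac14+\frac{\log(1+t)}{4L}\quad(0\le t\le d-1).$$
The function $b$ is increasing and takes values in $[\frac14,\frac12]$. Write $x_+=\max(x,0)$.

**Proposition 5.** *Let $\pi$ be a distribution on $\Omega$, let $\varphi:V\to[0,1]$, and let $U=\operatorname{opt}(\operatorname{supp}\pi,\varphi)$. Then*
$$\mu_\pi\big((\varphi-b(U))_+\big)\le KU.$$

To deduce Theorem 1, take $\pi$ uniform and $\varphi\equiv1$. Then $U$ is the maximum length of a ladder, and the proposition gives $d/8\le KU$. This proves the first assertion. If $\operatorname{Tdim}\le k$, then $d\le10^6k\log^2d$. This forces $d=O(k^2)$, so $\log d=O(\log k)$ and $d=O(k\log^2k)$.

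The rest of this section proves Proposition 5.

### Setup

Suppose $(\pi,\varphi)$ is a counterexample for which $S=\operatorname{supp}\pi$ has the smallest possible size. Put
$$\psi=(\varphi-b(U))_+,\qquad X=\{v:\psi(v)>0\}.$$
Note that $\varphi>\frac14$ on $X$. Define the *deficit* of a distribution $\sigma$ on $S$ by
$$\Delta(\sigma)=KU-\mu_\sigma(\psi).$$
By assumption, $\Delta(\pi)<0$.

Call $\sigma$ *proper* if its support is a proper subset of $S$. Suppose $\sigma$ is proper and $0\le\varphi'\le\varphi$. Then $U'=\operatorname{opt}(\operatorname{supp}\sigma,\varphi')$ is at most $U$, and minimality gives
$$\mu_\sigma\big((\varphi'-b(U))_+\big)\le\mu_\sigma\big((\varphi'-b(U'))_+\big)\le KU'. \tag{2}$$
In particular, $\Delta(\sigma)\ge0$ for every proper $\sigma$.

### Step 1. A largest cheap set

Call a nonempty set $Q\subseteq X$ *cheap* if, for every $z\in\{0,1\}^Q$, there is a distribution $\sigma_z$ on $\{h\in S:h|_Q=z\}$ with
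$$\Delta(\sigma_z)\le 8L|Q|.$$
These distributions are automatically proper.

We claim that a cheap set exists. Since $\mu_\pi(\psi)>0$, we have $|S|\ge2$. Let $u\in V$ be the longest common prefix of the leaves in $S$. Let $p=\Pr_\pi[h(u)=1]\in(0,1)$, and let $\pi_i$ be $\pi$ conditioned on $h(u)=i$. The definition of $\mu$ gives
$$\mu_\pi(\psi)=p(1-p)\psi(u)+(1-p)\mu_{\pi_0}(\psi)+p\,\mu_{\pi_1}(\psi).$$
Hence
$$(1-p)\Delta(\pi_0)+p\,\Delta(\pi_1)<p(1-p)\psi(u).$$
Both deficits are nonnegative. It follows that $u\in X$ and that both deficits are less than 1. Thus $\{u\}$ is cheap.

Fix a cheap set $Q$ of maximum size $r\ge1$, together with its distributions $\sigma_z$. By (L2),
$$r\le4U. \tag{3}$$

### Step 2. Banned sequences bound the cost of conditioning

**Claim A.** *Let $\sigma$ be proper with $\Delta(\sigma)\le8Lr$. Let $Z\subseteq X$ have size at most $d^6$, and let $Y=h|_Z$ for $h\sim\sigma$. Then $\mathbb E\,\Delta(\sigma|Y)\le32Lr$.*

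*Proof.* Let $j>r$. No $j$-element subset of $Z$ is cheap. On each such subset, ban a pattern that witnesses this. Every value $w$ of $Y$ with $\Delta(\sigma|Y=w)\le8Lj$ avoids all the bans. By Lemma 3, there are at most $(|Z|+1)^{j-1}\le d^{7j}$ such values.

Let $J(w)$ be the least integer $j>r$ with $\Delta(\sigma|Y=w)\le8Lj$. Then
$$\sum_w d^{-8J(w)}\le\sum_{j\ge2}d^{-j}\le1,\qquad J(w)\le 2r+\frac{\Delta(\sigma|Y=w)}{8L}.$$
Gibbs' inequality therefore gives
$$H(Y)\le 8L\,\mathbb E J(Y)\le16Lr+\mathbb E\,\Delta(\sigma|Y).$$
On the other hand, Lemma 4(b) gives $\mathbb E\,\Delta(\sigma|Y)\le8Lr+\frac12H(Y)$. Combining the two inequalities proves the claim. ∎

### Step 3. Making the distributions almost constant on each other's nodes

Fix $y\in\{0,1\}^Q$ with exactly $\lfloor r/2\rfloor$ ones. Let
$$\nu=\mu_{\sigma_y}+\frac1{2^r-1}\sum_{z\ne y}\mu_{\sigma_z}.$$
This measure has total mass at most $d/2$. There is a set $Z\subseteq X$ with $|Z|\le d^6$ such that, for all leaves $g,h$,
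$$g|_Z=h|_Z\quad\Longrightarrow\quad\nu\{v\in X:g(v)\ne h(v)\}\le d^{-4}. \tag{4}$$
If $\nu(X)=0$, take $Z=\emptyset$. Otherwise sample $d^6$ nodes of $X$ independently, with probabilities proportional to $\nu$. A given pair of leaves violates (4) with probability at most $(1-2d^{-5})^{d^6}\le e^{-2d}$. There are at most $4^d$ pairs, so some sample works.

Choose $g_z\sim\sigma_z$ independently for all $z\in\{0,1\}^Q$. Let $\tau_z$ be $\sigma_z$ conditioned on agreeing with $g_z$ on $Z$. For distinct $a,c\in\{0,1\}^Q$, put
$$\operatorname{err}(a,c)=\mathbb E_{h\sim\tau_a}\ \mu_{\tau_c}\{v\in X:h(v)\ne g_a(v)\}.$$
Call $z\ne y$ *good* if
$$\Delta(\tau_y)+\Delta(\tau_z)\le256Lr,\qquad \operatorname{err}(y,z)\le\frac1{2d^3},\qquad\operatorname{err}(z,y)\le\frac1{2d^3}. \tag{5}$$

Now also choose $z\ne y$ uniformly and independently. By Claim A, $\Delta(\tau_y)+\Delta(\tau_z)$ has expectation at most $64Lr$.

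Both errors have expectation at most $d^{-4}$. For $\operatorname{err}(z,y)$, fix $z$ and $g_z$ and average over $g_y$. Lemma 4(a) bounds the average of $\mu_{\tau_y}$ by $\nu$, so (4) applies. For $\operatorname{err}(y,z)$, fix $g_y$ and average over $z$ and $g_z$ in the same way.

By Markov's inequality, $z$ is good with probability at least $1-\frac14-\frac4d\ge\frac12$. We can therefore fix the leaves $g_z$ so that the set $G$ of good patterns satisfies
$$|G|\ge\frac{2^r-1}2\ge2^{r-2}. \tag{6}$$
In particular, $G$ is nonempty. For $\beta\in\{0,1\}$, write
$$X_z^\beta=\{v\in X:g_z(v)=\beta\}.$$

### Step 4. Joining two ladders

For a proper $\sigma$ and $E\subseteq X$, define the *robust value*
$$R(\sigma,E)=\min_{T,D}\ \operatorname{opt}(T,\varphi 1_{E\setminus D}).$$
The minimum is over $T\subseteq\operatorname{supp}\sigma$ with $\sigma(T)\ge1-1/d$ and over $D\subseteq V$ with $\mu_\sigma(D)\le1$. Clearly $R(\sigma,E)\le U$. Define the *slack*
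$$s(\sigma,E)=KR(\sigma,E)+2-\mu_\sigma(\psi1_E).$$
We claim that
$$s(\sigma,E)\ \ge\ \big(b(U)-b(R(\sigma,E))\big)\,\mu_\sigma(E)\ \ge\ 0. \tag{7}$$

To see this, let $T,D$ attain the minimum $R=R(\sigma,E)$. Put
$$f=(\varphi-b(R))1_E=(\psi+b(U)-b(R))1_E,$$
so that $0\le f\le1$. Applying (2) to $\sigma|T$ and $\varphi1_{E\setminus D}$ gives $\mu_{\sigma|T}(f1_{V\setminus D})\le KR$. Lemma 4(c) and $\mu_\sigma(D)\le1$ then give $\mu_\sigma(f)\le KR+2$, which is (7).

**Claim B.** *Let $z\in G$, and let $(a,c)$ be $(y,z)$ or $(z,y)$. Then*
$$R(\tau_a,X_c^1)+R(\tau_c,X_a^0)\le U.$$
*If some $u\in Q$ has $a(u)=0$ and $c(u)=1$, the bound improves to $U-\frac14$.*

*Proof.* Let $T_a$ consist of the leaves $h\in\operatorname{supp}\tau_a$ with
$$\mu_{\tau_c}\{v\in X:h(v)\ne g_a(v)\}\le\frac1{2d^2}.$$
Define $T_c$ symmetrically. By (5) and Markov's inequality, $\tau_a(T_a)$ and $\tau_c(T_c)$ are at least $1-1/d$. Consider two finite, nonempty families of ladders:

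- $\mathcal A$ consists of the ladders $A$ with leaves in $T_a$, nodes in $X_c^1$, and $\varphi(A)\ge R(\tau_a,X_c^1)$.
- $\mathcal B$ consists of the ladders $B$ with leaves in $T_c$, nodes in $X_a^0$, and $\varphi(B)\ge R(\tau_c,X_a^0)$.

Say that $A$ *spoils* $B$ if some leaf of $A$ is 1 at some node of $B$. Say that $B$ *spoils* $A$ if some leaf of $B$ is 0 at some node of $A$.

Let $A$ be drawn from any distribution on $\mathcal A$. For $v\in X_a^0$, let $q(v)$ be the probability that some leaf of $A$ is 1 at $v$. Such a leaf disagrees with $g_a$ at $v$. Since $A$ has at most $d$ leaves,
$$\sum_{v\in X_a^0}\mu_{\tau_c}(v)\,q(v)\le\frac1{2d}.$$
So $D=\{v\in X_a^0:q(v)>\frac1{2d}\}$ has $\mu_{\tau_c}(D)\le1$. By the definition of $R$ and (L1), some $B\in\mathcal B$ has no node in $D$. This $B$ is spoiled with probability at most $\frac{d-1}{2d}$.

By the minimax theorem, there is a distribution on $\mathcal B$ such that each fixed $A\in\mathcal A$ spoils a random $B$ with probability at most $\frac{d-1}{2d}<\frac12$. Symmetrically, there is a distribution on $\mathcal A$ such that each fixed $B\in\mathcal B$ spoils a random $A$ with probability less than $\frac12$.

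Draw $A$ and $B$ independently from these two distributions. With positive probability, neither spoils the other. Then (L3) gives $\varphi(A)+\varphi(B)\le U$. If $u$ exists, (L3) gives $\varphi(A)+\varphi(u)+\varphi(B)\le U$, and $\varphi(u)>\frac14$. ∎

Put $\Lambda=260Lr$, and let $z\in G$. Since $z\ne y$, the improved bound holds for at least one of the two orders. Adding the bounds for both orders gives
$$\sum_{\beta\in\{0,1\}}\big(R(\tau_y,X_z^\beta)+R(\tau_z,X_y^\beta)\big)\le2U-\tfrac14 .$$
The four corresponding slacks therefore sum to at most
$$\Delta(\tau_y)+\Delta(\tau_z)+8-K/4\ \le\ \Lambda-K/4.$$
Each slack is nonnegative by (7). Consequently
$$K\le4\Lambda,\qquad s(\tau_y,X_z^\beta)\le\Lambda\quad(z\in G,\ \beta\in\{0,1\}). \tag{8}$$
The first inequality gives
$$r\ge96L\ge384. \tag{9}$$

### Step 5. Every good pattern splits the nodes unevenly

Let $F(x)=x\log(1/x)$ and $\delta=r/(40U)$. By (3), $\delta\le\frac1{10}$. The function $F$ increases on $(0,1/e]$, and $F(\frac1{32})>\frac1{10}$. So there is a unique $\theta\in(0,\frac1{32})$ with $F(\theta)=\delta$. We record that
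$$\theta U\log\frac1\theta=\frac r{40},\qquad \theta U\le\frac r{200},\qquad \frac{9L\Lambda}{KU}=\frac{0.0234\,r}{U}\le\delta. \tag{10}$$

**Claim C.** *For each $z\in G$ there is $\beta_z\in\{0,1\}$ such that $E_z=X_z^{\beta_z}$ satisfies*
$$\mu_{\tau_y}(E_z)\le\theta KU-5\Lambda.$$

*Proof.* Since $\mu_{\tau_y}(\psi)\le KU$, we can choose $\beta_z$ with $\mu_{\tau_y}(\psi1_{E_z})\le KU/2$. Put
$$R=R(\tau_y,E_z),\qquad x=\frac{\mu_{\tau_y}(E_z)}{KU},\qquad\kappa=\frac{5\Lambda}{KU}.$$
By (8) and $U<d$, we have $\kappa\ge1/d$. By (10), we have $\kappa<\frac1{10}$.

The slack bound in (8), together with $\psi\le1$, gives $KR\le KU\min(x,\frac12)+\Lambda$. Since $K\le4\Lambda$,
$$\frac{1+R}{1+U}\le\frac{K+KR}{KU}\le\min(x,\tfrac12)+\kappa.$$
By the definition of $b$, we have $b(U)-b(R)=\frac1{4L}\log\frac{1+U}{1+R}$. Thus (7) and (8) yield
$$x\log\frac1{\min(x,\frac12)+\kappa}\le\frac{4L\Lambda}{KU}.$$
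The right side is at most $\frac1{10}$. If $x\ge\frac12$, the left side is at least $\frac12\log\frac53>\frac1{10}$. Hence $x<\frac12$, and
$$F(x+\kappa)\le\frac{4L\Lambda}{KU}+\kappa\log\frac1\kappa\le\frac{9L\Lambda}{KU}\le\delta.$$
Now $x+\kappa<0.6$, while $F>\delta$ on $(\theta,0.6]$. Therefore $x+\kappa\le\theta$, as claimed. ∎

### Step 6. A nearly optimal ladder that mostly avoids the sets $E_z$

Let $\eta(v)$ be the fraction of $z\in G$ for which $v\in E_z$. By Claim C, $\mu_{\tau_y}(\eta)\le\theta KU-5\Lambda$.

Put $\varphi'=(\varphi-\eta)_+1_X$. Then $(\varphi'-b(U))_+\ge\psi-\eta$ everywhere. By (2) and $\Delta(\tau_y)\le\Lambda$,
$$K\operatorname{opt}(\operatorname{supp}\tau_y,\varphi')\ \ge\ KU-\Delta(\tau_y)-\mu_{\tau_y}(\eta)\ \ge\ (1-\theta)KU.$$
Take an optimal ladder and use (L1) to delete the nodes at which $\varphi'=0$. This gives a ladder $A$ with nodes in $X$, leaves in $\operatorname{supp}\tau_y$, and $\varphi(A)-\eta(A)\ge(1-\theta)U$. Since also $\varphi(A)\le U$,
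$$\varphi(A)\ge(1-\theta)U,\qquad\eta(A)\le\theta U,\qquad|A|\le4U. \tag{11}$$

The average of $|A\cap E_z|$ over $z\in G$ equals $\eta(A)$. So at least half of the $z\in G$ satisfy $|A\cap E_z|\le2\theta U$. By (1) and (10), the number of possible pairs $(\beta_z,A\cap E_z)$ for these $z$ is at most
$$2\,\theta^{-2\theta U}(1+\theta)^{4U}\le2^{1+r/20+6\theta U}\le2^{1+r/10}.$$
By (6), some set $G'\subseteq G$ with $|G'|\ge2^{0.9r-4}$ shares a single such pair $(\beta,D)$.

Delete the nodes of $D$ from $A$ to obtain a ladder $A'$. Then $\varphi(A')\ge U-3\theta U$. Moreover, for every $z\in G'$, the leaf $g_z$ has the constant value $1-\beta$ on the nodes of $A'$.

### Step 7. The contradiction

Let $Q'=\{v\in Q:y(v)=\beta\}$ and $n=|Q'|$. By the choice of $y$, we have $n\ge(r-1)/2$. Every leaf of $A'$ restricts to $y$ on $Q$, so it has the constant value $\beta$ on $Q'$.

Suppose the leaves $g_z$ with $z\in G'$ realize every pattern on some $P\subseteq Q'$. By (L2), they give a ladder $B$ with node set $P$. By (L3), we can join $A'$ and $B$, placing $A'$ first if $\beta=0$ and $B$ first if $\beta=1$. Hence $\varphi(A')+|P|/4\le U$, and so
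$$|P|\le12\theta U\le0.06\,r.$$

On every larger subset of $Q'$, these leaves therefore omit a pattern, which we ban. By Lemma 3 and (1) with $x=\frac18$, the number of their restrictions to $Q'$ is at most
$$\sum_{i\le0.06r}\binom ni\le8^{0.06r}(9/8)^n\le2^{0.18r+0.17n}.$$
On the other hand, $g_z|_Q=z$. So the number of restrictions is at least
$$|G'|/2^{r-n}\ge2^{n-0.1r-4}.$$
Thus $0.83n\le0.28r+4$. Since $n\ge(r-1)/2$, this gives $r<33$, contradicting (9).

This proves Proposition 5 and Theorem 1. ∎

## 4. Proof of Corollary 2

**Part 1.** Reversing the order of the indices shows that $\operatorname{Tdim}(\mathcal H^*)=\operatorname{Tdim}(\mathcal H)$. By the first of Hodges' bounds, this is less than $2^{\ell+1}$. Now apply Theorem 1 to $\mathcal H^*$.

For the lower bound, take the standard example of the $2^\ell$ coordinate functions on $\{0,1\}^{2^\ell}$. This class has Littlestone dimension $\ell$, and its dual has Littlestone dimension $2^\ell$.

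**Stable graphs.** Suppose the class of neighbourhoods of a $k$-stable graph has threshold dimension $m$. Then there are vertices $a_1,\dots,a_m,b_1,\dots,b_m$ with $a_i\sim b_j\iff i\le j$. The $a_i$ are distinct, the $b_j$ are distinct, and $a_i\neq b_i$.

Join two indices $i,j$ when $a_i=b_j$ or $a_j=b_i$. This graph on the indices has maximum degree at most 2, so it has an independent set of size at least $m/3$. Hence $m<3k$. By Theorem 1, the class of neighbourhoods has Littlestone dimension $\ell=O(k\log^2k)$.

**Part 2.** Coregliano and Jeronimo [CJ] prove that sufficiently large graphs of Littlestone dimension at most $\ell$ have equipartitions into $(1+o(1))\varepsilon^{-\ell-1}$ parts that are $\varepsilon$-good. Here $\ell$ is fixed and $\varepsilon\to0$. Their parts are in fact $\varepsilon$-excellent in the sense of [MS]. This gives the upper bound.

For the lower bound, let $m=k-1$, let $\varepsilon\le 1/(2m)$, and put $q=\lfloor1/(2\varepsilon)\rfloor$. Take $N>2mq$ copies of each point of $\{1,\dots,q\}^m$. Add $mq$ test vertices $(i,a)$, where $(i,a)$ is adjacent to the points whose $i$th coordinate is $a$.

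Every edge has an endpoint of degree $m<k$. The forbidden configuration has an edge $a_1b_k$ whose endpoints both have degree at least $k$. So the graph is $k$-stable.

Let $P$ be $\varepsilon$-good with $|P|\ge N$. More than half of $P$ consists of points. So for each $i$, some test vertex $(i,a)$ has more than $|P|/(2q)\ge\varepsilon|P|$ neighbours in $P$, and hence at least $(1-\varepsilon)|P|$. It follows that at least $(1-m\varepsilon)|P|$ vertices of $P$ are copies of one point. Thus $|P|\le2N$, and any partition into $\varepsilon$-good sets has at least $q^m/2$ parts.

**Part 3.** We use the type-tree argument of [MS, MT, CF]. Choose a vertex as the root, split the remaining vertices according to adjacency to it, and recurse on each part. Suppose the resulting binary tree has $t$ levels. On a branch, each vertex is adjacent to all later vertices or to none. So there is a clique or independent set of size at least $t/2$.

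The thicket Sauer–Shelah lemma ([B]; [CF, Theorem 2.5]) says that a class of Littlestone dimension $\ell$ realizes at most $\sum_{i\le\ell}\binom ji$ paths in any labelled binary tree of depth $j$. Complete the first $j$ levels of our tree arbitrarily. The neighbourhood of each vertex at depth $j$ realizes the path leading to that vertex. So there are at most $(j+1)^\ell$ vertices at depth $j$. Thus $n\le t^{\ell+1}$, which proves the lower bound.

For the upper bound on the exponent, take the random graph $G(n,p)$ with $p=n^{-4/k}$. The expected number of forbidden configurations is at most $n^{2k}p^{k(k+1)/2}=n^{-2}$. By the same first-moment method, with high probability there is no clique of size $k+1$, and the independence number is $O(n^{4/k}\log n)$. ∎
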